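\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Bar-Natan skein modules and bridge number under ribbon concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a ribbon concordance cannot lower the bridge number, provided the knot it starts from has no essential tangle decomposition. This follows from a transfer map between the Bar-Natan skein modules of the two knot exteriors, which we construct for every ribbon concordance. The construction uses Khovanov complexes over a Heegaard surface to turn surfaces in dimension four into surfaces in dimension three.
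\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ribbon concordance was introduced by Gordon~\cite{Go}. One writes $J\le K$ when the knots $J\times\{0\}$ and $K\times\{1\}$ cobound a smooth annulus in $S^3\times[0,1]$ with no local maximum. This is a partial order~\cite{Ag}, and smaller knots are expected to be simpler. The expectation has been confirmed for the Alexander polynomial~\cite{Gi}, for the genus and knot Floer homology~\cite{Ze}, for Khovanov homology~\cite{LZ}, and for the simplicial volume of fibered knots~\cite{AR}. Problem 1.53 of the K3 list~\cite{K3} asks which knot invariants are monotone. We consider the bridge number.

\begin{question}\label{q}
Does $J\le K$ imply $\br(J)\le\br(K)$?
\end{question}

The earlier results known to us bound $\br(K)$ from below by a monotone algebraic invariant, and they apply when this bound happens to be sharp for $J$. The closest is due to Juh\'asz, Miller and Zemke~\cite{JMZ}. They use the torsion order of knot Floer homology, which settles the case where $J$ is a torus knot. For an alternating $J$, their bound is at most two. Other bounds come from branched covers and from representation varieties (see~\cite{DLVW}).

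We replace these sharpness assumptions by a topological one. Let $s(J)$ be the least $m\ge1$ such that the exterior of $J$ contains an essential planar surface bounded by $2m$ meridians. Here essential means connected, incompressible and not boundary-parallel. Such a surface is an essential $m$-string tangle decomposition of $J$, and we put $s(J)=\infty$ if there is none. Our main result (Theorem~\ref{thm:main}) is that
\[
J\le K\quad\Longrightarrow\quad \br(K)\ \ge\ \min\{\br(J),\,s(J)+1\}.
\]
This answers Question~\ref{q} for every $J$ with no essential tangle decomposition, with no assumption on $K$ or on the concordance. All small knots~\cite{CGLS} and all knots of tunnel number one~\cite{GR} are of this kind. We do not settle the question when $s(J)<\br(J)-1$, for instance when $J$ is composite.

The proof takes place in the skein module of dotted surfaces in a knot exterior $X_K$, studied by Asaeda--Frohman~\cite{AF} and Kaiser~\cite{Ka}. A bridge sphere gives a linear relation between two boundary-parallel surfaces. In characteristic two, and in the absence of essential tangle decompositions, this relation detects the bridge number. It therefore suffices to build a linear map from the skein module of $X_K$ to that of $X_J$ which preserves boundary-parallel surfaces. Theorem~\ref{thm:transfer} does so for every ribbon concordance.

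For a product $\Sigma\times I\times I$, Khovanov's functor over the surface $\Sigma$ already turns knotted surfaces into combinations of surfaces in $\Sigma\times I$, see~\cite{BN,QW,Q}. To pass to the exterior of a concordance, we use the handle calculus of skein lasagna modules~\cite{MWW}. We treat $1$-handles with Rozansky's projector~\cite{Ro,Wi,RSWWZ}, and $2$-handles with cables, following Manolescu--Neithalath~\cite{MN}.

The difficulty is that the $2$-handles of a ribbon concordance cancel the $1$-handles only in homology, so there is no evident way to cap off their cables. We show that, after enough full twists, the inclusion of a cable running around a boundary component of $\Sigma$ factors through turnbacks (Proposition~\ref{prop:hole}). The turnbacks can then be pulled out of the $1$-handles. The twists are an algebraic substitute for a dual $2$-handle, as in the work of Sullivan--Zhang~\cite{SZ}.

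\section{Surfaces and skein modules}

Everything is smooth, and all vector spaces are over $\F$.

\subsection{Skein modules}

\begin{definition}\label{def:skein}
Let $Y$ be a compact $3$-manifold and $c\subset\partial Y$ a closed $1$-manifold. The space $\Sk(Y;c)$ is spanned by compact properly embedded surfaces with boundary $c$, carrying dots, up to isotopy rel boundary and the following relations.
\begin{enumerate}
\item A surface with two dots on one component is zero.
\item A sphere bounding a ball disjoint from the rest of the surface is a factor $0$ if it has no dot, and a factor $1$ if it has one dot.
\item (Neck cutting.) If $D$ is a disk with $D\cap F=\partial D$, then $F=F_1+F_2$. Here $F_i$ is the result of surgery along $D$, with an extra dot on the $i$-th copy of $D$.
\end{enumerate}
\end{definition}

For a knot exterior $X_K$, the curve $c$ will always consist of $2\ell$ meridians, with $\ell\ge1$. They cut $\partial X_K$ into two alternating families of $\ell$ annuli. Push the annuli of one family into $X_K$ and put one dot on each. The two families give two elements $A_+,A_-\in\Sk(X_K;c)$.

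\begin{lemma}\label{lem:bridge}
If $\ell=\br(K)$, then $A_+=A_-$.
\end{lemma}

\begin{proof}
A bridge sphere gives a connected planar surface with boundary $c$. Put one dot on it. Cutting a separating neck of a dotted component leaves one dot on each piece. Cutting along $\ell-1$ disks that separate the bridges on one side therefore gives $A_+$, and the other side gives $A_-$.
\end{proof}

\subsection{Khovanov complexes}

Let $\Sigma$ be a compact oriented surface with $2p$ marked boundary points. The objects of Bar-Natan's category $\BN(\Sigma)$ are finite sums of shifted crossingless tangles in $\Sigma$, which we call \emph{flat}. The morphisms are given by skein modules of $\Sigma\times[0,1]$. A surface $F$ with $d$ dots has quantum degree $p-\chi(F)+2d$. We omit quantum shifts from the notation, and all maps that we choose are homogeneous.

\begin{theorem}[Bar-Natan~\cite{BN}]\label{thm:BN}
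An oriented tangle diagram $D$ on $\Sigma$ gives a bounded complex $[D]$ over $\BN(\Sigma)$. An oriented dotted cobordism $F\subset\Sigma\times\mathbb R\times[0,1]$ gives a chain map $[F]$, of homological degree zero and of quantum degree as above. Its homotopy class depends only on the isotopy class of $F$ rel boundary. These assignments respect composition and gluing of surfaces, and $[F]=F$ when $F\subset\Sigma\times\{0\}\times[0,1]$.
\end{theorem}

The proof in~\cite{BN} checks local movie moves, so it applies to any $\Sigma$; see~\cite{QW,Q} for versions over surfaces that control signs. Modulo two there are no signs, and a dot slides past a crossing up to homotopy. Orientations enter only through an overall shift, determined by the numbers of positive and negative crossings. The maps $[F]$ satisfy the relations of Definition~\ref{def:skein} for balls and necks embedded in dimension four, since these can be shrunk and placed in a level $\Sigma\times\{*\}\times[0,1]$.

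We need the following case of the non-negativity of the grading~\cite{QW}.

\begin{lemma}\label{lem:positive}
Suppose that $\Sigma$ is connected with non-empty boundary, and that $B$ is a union of disjoint non-contractible simple closed curves. Then $B$ has no non-zero endomorphism of negative quantum degree.
\end{lemma}

\begin{proof}
A cobordism from $B$ to $B$ has no disk component. A sphere component bounds a ball, and the relations remove it along with everything inside. All other components have $\chi\le0$.
\end{proof}

We will often insert a bounded above complex into a diagram and simplify the result for each of its terms separately. By the perturbation lemma, these simplifications assemble into a homotopy equivalence of total complexes. In particular, the total complex is contractible if each term gives a contractible complex. We call this arguing \emph{termwise}.

\section{Turnbacks and full twists}

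In this section $k$ and $j$ are even.

\subsection{Negligible complexes}

Let $\cC_k$ be the homotopy category of bounded complexes over a rectangle with $k$ points at the top and $k$ at the bottom. Let $\cC_k^-$ be its bounded above version. Stacking is written as a product, with unit $\one$, and $\sqcup$ denotes juxtaposition. Every flat tangle is isomorphic to a sum of circle-free ones. Morphism spaces between the latter are finite-dimensional and non-negatively graded, and only identities have degree zero. Hence each bounded complex is equivalent to a \emph{minimal} one, whose differential has no invertible entry.

A \emph{cup diagram} is a circle-free flat tangle from $j$ points to $k$ points with no arc joining two of the $j$ points. When $j=0$ we call it a \emph{matching}. Every circle-free flat tangle has the form $u\bar v$, where $u$ and $v$ are cup diagrams from $j$ points and the bar denotes reflection. The number $j$ is its \emph{through-degree}. The tangles $u$ and $\bar u$ are biadjoint up to quantum shift.

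For $j\ge2$, let $\cS_j$ be the additive category generated by the tangles of through-degree less than $j$. It is an ideal for stacking. Every $T\in\cC_k^-$ lies in a triangle
\begin{equation}\label{eq:R}
T'\longrightarrow T\longrightarrow R_j(T)
\end{equation}
where $T'$ is a bounded above complex over $\cS_j$ and $R_j(T)$ receives no non-zero map from such complexes. To obtain $T'$, take a projective resolution of the complex of modules $\Hom(-,T)$ over the finite-dimensional algebra of $\cS_j$. By orthogonality, $R_j$ is a triangulated functor and $\Hom(R_jT,R_jU)=\Hom(T,R_jU)$. Compare~\cite{CH}.

For $j=2$ and $T=\one$, we write this triangle as
\[
P\xrightarrow{\ \iota\ }\one\longrightarrow Q .
\]
The complex $P$ is Rozansky's projector~\cite{Ro}. By adjunction, every map $a\bar b\to\one$, with $a,b$ matchings, factors through the saddle map $a\bar a\to\one$. We may therefore take $P$ in degrees $\le0$, with $P^0=\bigoplus_a a\bar a$.

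Call a bounded above complex of tangles $N$ \emph{negligible} if $\bar aNb$ is acyclic for all matchings $a$ and $b$. An acyclic bounded above complex of projective modules is contractible. So it is equivalent to ask that $Nb\simeq0$ for all $b$, or that $\bar aN\simeq0$ for all $a$. Negligible complexes form an ideal, closed under cones and under rotation by $\pi$. The complex $Q$ is negligible. Arguing termwise, the product of a negligible complex with a bounded above complex of through-degree zero tangles is contractible, in either order.

\subsection{Full twists}

Consider the crossing whose complex has the turnback resolution in degree $-1$ and the identity resolution in degree $0$. Let $\Delta_k$ be the complex of the full twist on $k$ strands made of these crossings, shifted so that its top term lies in degree $k^2/2$. This top term is $\one$, and all other terms have smaller through-degree. For a cup diagram $u$ from $j$ points,
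\begin{equation}\label{eq:untwist}
\Delta_k\,u\simeq u\,\Delta_j ,
\end{equation}
with a quantum shift depending only on $k$ and $j$. Indeed, the two tangles are isotopic. If the through strands are oriented in parallel, the left side has $(k^2-j^2)/2$ crossings between antiparallel strands, and the oriented normalization raises each of them by one degree.

The next two lemmas are forms of Rozansky's convergence theorem~\cite{Ro,Wi}. For the first we use a device from the proof of Queffelec's positivity theorem~\cite{Q}: an extreme term of a minimal complex gives a non-zero morphism, which duality converts into a morphism involving a simpler complex.

\begin{lemma}\label{lem:converge}
For $m\ge1$, the complex $\Delta_k^m$ is equivalent to one in degrees $\ge0$ whose terms of positive through-degree lie in degrees $\ge2m$.
\end{lemma}

\begin{proof}
Take first $m=1$ and induct on $k$, the case $k=0$ being trivial. Let $j\in\{0,2\}$. If $j=2$, work modulo the morphisms that factor through $\cS_2$; if $j=0$, take no quotient. The minimal complex of $\Delta_k$ remains minimal, and its surviving terms are those of through-degree at least $j$. Let $x$ be a surviving term of lowest homological degree $d$. We must show that $d\ge j$.

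If $x=\one$, then $d=k^2/2\ge2$. Otherwise $x=u\bar v$ has through-degree $j'<k$. The projection $\Delta_k\to x[-d]$ is a chain map, and by minimality it is not null-homotopic. Multiplying by $\Delta_k^{-1}$ gives a non-zero map
\[
\one\longrightarrow u\,\Delta_{j'}^{-1}\,\bar v\,[-d].
\]
So $\Delta_{j'}^{-1}$ has a term of through-degree at least $j$ in degree $-d$. Since $\Delta_{j'}^{-1}$ is the dual complex of $\Delta_{j'}$, induction gives $d\ge j$.

For general $m$, multiply by $\Delta_k$ termwise. By~\eqref{eq:untwist} and the case $m=1$, a term of through-degree zero is unchanged. Any other term is replaced by terms of no lower degree, and those of positive through-degree are at least two degrees higher.
\end{proof}

\begin{lemma}\label{lem:tau}
There is a positive power $\Omega_k$ of $\Delta_k$ and a map $\tau\colon\one\to\Omega_k$ with negligible cone.
\end{lemma}

\begin{proof}
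Choose an equivalence $a\simeq\Delta_ka$ for each matching $a$. Then $\Delta_k$ induces an automorphism of the finite ring $\bigoplus_{a,b}\Hom(a,b)$. Let $r$ be its order, and represent $\Omega_k=\Delta_k^r$ by a complex $Z^0\to Z^1\to\cdots$ as in Lemma~\ref{lem:converge}. We obtain equivalences $a\to\Omega_ka$ that are natural in $a$ up to homotopy. There are no terms of negative degree, so they are strictly natural. They amount to a natural transformation $a\to Z^0a$ whose composite with the differential is zero.

For $x=a\bar b$, the maps $\one\to x$ correspond bijectively to the natural transformations from the identity to $x\cdot(-)$ on matchings. Indeed, the adjunction between $b$ and $\bar b$ identifies both with $\Hom(b,a)$. Since $Z^0$ and $Z^1$ have through-degree zero, our natural transformation comes from a chain map $\tau$. It is an equivalence on each matching.
\end{proof}

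We now remove the through-degrees one at a time. The maps used for this resemble the eigenmaps of Elias--Hogancamp~\cite{EH}, and the induction follows the pattern of periodic self-maps in homotopy theory~\cite{HS}.

\begin{lemma}\label{lem:E}
There is a map $p\colon E\to\one$ in $\cC_k$ such that:
\begin{enumerate}
\item all terms of $E$ have through-degree zero;
\item $E$ lies in the triangulated subcategory generated by the powers $\Omega_k^m$, $m\ge0$;
\item $Ea\to a$ has a section for every matching $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity of $\one$ satisfies (2) and (3). Suppose that $E\to\one$ satisfies (2) and (3), and that its terms have through-degree at most $j$, with $j\ge2$. We will lower $j$ by two.

Put $\Psi=\Delta_k[j^2/2]$ and $R=R_j$. Both $\Psi$ and its inverse preserve complexes over $\cS_j$, so $\Psi$ commutes with $R$. Equation~\eqref{eq:untwist} has two consequences, once the quantum shift of $\Psi$ is suitably chosen. First, $\Psi R(x)\cong R(x)$ for every flat $x$ of through-degree at most $j$. Second, if $x\in\cS_j$, then $\Psi x$ is equivalent to a complex over $\cS_j$ in degrees $\le-2$.

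By the first statement, all the objects $\Psi^mR(E)$ are iterated cones of one fixed finite list of objects, namely the shifted images under $R$ of the terms of $E$. Morphism sets between such iterated cones are finite, because $\Hom(RT,RU)=\Hom(T,RU)$ is finite for bounded $T$. So the $\Psi^mR(E)$ fall into finitely many isomorphism classes. As $\Psi$ is invertible, $R(E)\cong\Psi^mR(E)$ for all sufficiently divisible $m$.

Let $E'\to E\to R(E)$ be the triangle~\eqref{eq:R}. By the second statement, $\Hom(E,\Psi^mE'[1])=0$ for large $m$. Hence the map $E\to R(E)\cong\Psi^mR(E)$ lifts to
\[
f\colon E\longrightarrow\Psi^mE ,
\]
and $R(f)$ is invertible. Let $\widetilde E\to E$ be the fiber of $f$. It is bounded and equivalent to a complex over $\cS_j$, so its minimal complex has through-degree less than $j$. If $\Delta_k^m$ is a power of $\Omega_k$, then $\widetilde E$ satisfies (2). Finally, $\Psi^mEa\simeq Ea[mj^2/2]$ by Lemma~\ref{lem:tau}. Since $Ea$ is bounded, $fa=0$ for large $m$, and so $\widetilde Ea\to Ea$ has a section.
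\end{proof}

\subsection{A cable around a hole}

Let $\mathbb A$ be an annulus with two adjacent groups of $k$ points on its outer boundary. Let $\gamma$ consist of $k$ nested arcs that join the two groups by going around the hole. Attaching $T\in\cC_{2k}$ along the marked points gives a complex $T\gamma$ over $\BN(\mathbb A)$. Filling the hole turns $\gamma$ into a matching $\gamma_0$.

Write $\Theta_m=\Omega_k^m\sqcup\Omega_k^m$, and let $\tau_m=\tau^m\sqcup\tau^m\colon\one\to\Theta_m$.

\begin{proposition}\label{prop:hole}
Let $p\colon E\to\one$ be given by Lemma~\ref{lem:E} for $2k$ strands. For large $m$, the map $\tau_m\colon\gamma\to\Theta_m\gamma$ factors up to homotopy as
\[
\gamma\xrightarrow{\ g\ }\Theta_mE\gamma\xrightarrow{\ p\ }\Theta_m\gamma .
\]
\end{proposition}

\begin{proof}
For $T\in\cC_{2k}$, filling the hole gives maps
\[
\phi_T\colon\Hom(\gamma,\Theta_mT\gamma[i])\longrightarrow\Hom(\gamma_0,\Theta_mT\gamma_0[i]).
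\]
Call $T$ \emph{good} if, for each $i$, this map is bijective for all large $m$. By the five lemma, good objects form a triangulated subcategory.

The object $\one$ is good, and in fact $\phi_\one$ is always bijective. Indeed, $\gamma$ and the terms of $\Theta_m\gamma$ miss an arc $z$ joining the two boundary circles of $\mathbb A$. A cobordism between them meets the disk $z\times[0,1]$ in circles, which neck cutting removes. Thus every morphism comes from the disk obtained by cutting $\mathbb A$ along $z$. The inclusion of this disk in the filled annulus induces a bijection on morphisms, which proves the claim.

A negligible $T$ is good. It kills the terms of $\Theta_m$ of through-degree zero, so by Lemma~\ref{lem:converge} the complex $\Theta_mT$ is equivalent to one whose lowest degree tends to infinity with $m$. Both sides of $\phi_T$ then vanish for large $m$.

By Lemma~\ref{lem:tau}, all powers of $\Omega_{2k}$ are good, and hence so is $E$. Choose a section $\gamma_0\to E\gamma_0$ of $p$ and compose it with $\tau_m$. For large $m$, the result is $\phi_E(g)$ for some $g$. Then $\phi_\one(pg)=\phi_\one(\tau_m)$, so $pg=\tau_m$.
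\end{proof}

\section{Transfer along a ribbon concordance}

Fix $J\le K$ and write $X=X_J$.

\subsection{Handles}

After band slides, $K$ is obtained from the split union of $J$ and an unlink $U_1\cup\dots\cup U_n$ by attaching $n$ bands, the $i$-th of which joins $U_i$ to $J$. The exterior $W$ of the resulting concordance is built from $X\times[-1,1]$ by attaching $n$ one-handles and $n$ two-handles on the top side~\cite[Section 6.2]{GS}. The $i$-th attaching circle $\Lambda_i$ is a band sum of a meridian $\mu_i$ of $J$ and a meridian $t_i$ of $U_i$. The band of this sum follows the core of the $i$-th ribbon band, and we call it the $i$-th \emph{finger}. The loop $t_i$ runs once over the $i$-th one-handle and misses the others.

Choose a Heegaard diagram for $X$ with meridional sutures~\cite{Ju}. Thus $X$ is $\Sigma\times[0,1]$ with two-handles attached along multicurves $\alpha\subset\Sigma\times\{0\}$ and $\beta\subset\Sigma\times\{1\}$. We choose the sutures so that $\partial\Sigma$ has a component next to each $\mu_i$, and at least one further component $\partial_0$. No curve of $\beta$ bounds a disk in $\Sigma$, since $\partial X$ contains no sphere. We take $c\subset\Sigma\times\{0\}$ parallel to $\partial_0$.

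Attach $n$ untwisted bands $h_1,\dots,h_n$ side by side along $\partial_0$. This gives a surface $\Sigma^+$, which is $\Sigma$ with $n$ extra holes, and a corresponding $3$-manifold $X^+\supset X$. Slide the feet of the one-handles of $W$ across the corner to $\partial X\times[-1,1]$. This identifies the union of $X\times[-1,1]$ and the one-handles with $X^+\times[-1,1]$, with $\Lambda=\bigcup\Lambda_i$ in $X^+\times\{1\}$.

Next push $\Lambda$ off the handles of $\alpha$ and $\beta$, thin these handles towards height $0$, and move $\Lambda$ across the corner into $\Sigma^+\times\{1\}\times[-1,1]$. Regarding $[0,1]$ as time, we get
\begin{equation}\label{eq:W}
W=\bigl(\Sigma^+\times[-1,1]\times[0,1]\bigr)\cup\text{two-handles},
\end{equation}
with handles attached along $\alpha$ at time $0$ and along $\beta\cup\Lambda$ at time $1$. These identifications can be made away from any given surface in $X\times\{0\}$ with boundary $c$.

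In the projection to $\Sigma^+$ we may assume the following. All framings are blackboard framings. The loop $t_i$ crosses $h_i$ once and misses the other bands. A collar $\mathbb A_i$ of the boundary component next to $\mu_i$ meets $\beta\cup\Lambda$ in a single arc, the tip of the $i$-th finger, which goes around the hole.

\subsection{One-handles}

Let $D$ be a diagram on $\Sigma^+$ that meets the cocores of each $h_i$ an even number of times. Choose a cocore of each $h_i$ transverse to $D$ and insert $P$ along it. Then fill the $n$ extra holes. This gives a bounded above complex $\langle D\rangle$ over $\BN(\Sigma)$. We allow $D$ to have \emph{boxes}, that is, regions of $\Sigma$ filled with arbitrary bounded above complexes.

The next lemma is an instance of the trace formalism for link homology; compare~\cite{BPW,RSWWZ}.

\begin{lemma}\label{lem:shadow}
An oriented dotted cobordism $F$ over $\Sigma^+$ that is constant over the boxes induces a homotopy class of maps $\langle F\rangle$, natural in the contents of the boxes. These maps respect composition, isotopy away from the boxes, and the relations of Definition~\ref{def:skein}. If $F$ avoids the $h_i$, then $\langle F\rangle=[F]$.
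\end{lemma}

\begin{proof}
For any tangle complex $T$, the two maps $PT\leftarrow PTP\to TP$ are equivalences, because $Q$ is negligible. So two choices of cocore give canonically equivalent complexes. Inserting three projectors shows that these equivalences are transitive.

Near any time in a generic movie, there are cocores that are transverse to the frames and miss their singular points. Over a short interval, the movie is then a tangle cobordism over the surface cut along these cocores, with the boxes removed. Apply Theorem~\ref{thm:BN}, then glue in the projectors and the contents of the boxes. If two systems of cocores are both suitable, the movie also acts on the complex with projectors along both, compatibly with the two equivalences above. Composing over a subdivision of the time interval therefore gives a well-defined map.

For a generic isotopy of cobordisms, divide the square of parameters into small rectangles, over each of which a single system of cocores is suitable. By Theorem~\ref{thm:BN}, the two ways around each rectangle give the same map. The relations are local, and the last assertion is clear.
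\end{proof}

\subsection{Two-handles}

Let $B$ be a union of parallel copies of curves of $\beta$, and let $k_1,\dots,k_n$ be even. Consider the diagram made of $B$ and of $k_i$ parallel copies of each $\Lambda_i$. We only use \emph{balanced} orientations, in which half of the copies of each $\Lambda_i$ run each way. Exactly half of the crossings are then positive, so the complex does not depend on the balanced orientation chosen.

Inside $\mathbb A_i$, the diagram is the tangle $\gamma$ of Proposition~\ref{prop:hole}. For a tuple $T=(T_i)$ with $T_i\in\cC_{k_i}^-$, replace it by $(T_i\sqcup\one)\gamma$, and let $\cL(T)$ be the result of applying $\langle-\rangle$. Operations on tuples are componentwise. Our goal is a map $\cL(\one)\to B$ that behaves like capping off the copies of $\Lambda$ with disks.

\begin{proposition}\label{prop:split}
There are maps $\rho_T\colon\cL(T)\to\cL(PT)$, natural in $T$, and a tuple of maps $\eta\colon\one\to C$ of bounded complexes with negligible cones, such that
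\[
\rho_T\circ\iota=\id
\qquad\text{and}\qquad
\cL(\eta)\circ\iota\circ\rho_\one=\cL(\eta).
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:hole} in each $\mathbb A_i$. Let $\cM(T)$ be the complex obtained by filling $\mathbb A_i$ with $(T_i\sqcup\one)\Theta_mE\gamma$. Sliding the second factor of $\Theta_m$ around the hole identifies $(T_i\sqcup\one)\Theta_m\gamma$ with $(T_iC_i\sqcup\one)\gamma$, where $C_i$ is the product of $\Omega_{k_i}^m$ and its rotation. Under this identification, $\tau_m$ becomes a map $\eta_i\colon\one\to C_i$ with negligible cone. We get a commutative diagram whose rows compose to the maps induced by $\eta$:
\[
\begin{CD}
\cL(PT) @>g>> \cM(PT) @>p>> \cL(PTC)\\
@V\iota VV @V\iota VV @V\iota VV\\
\cL(T) @>g>> \cM(T) @>p>> \cL(TC).
\end{CD}
\]
The top composite is an equivalence, because $P$ kills negligible complexes. We claim that the middle vertical map is also an equivalence.

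Put an extra box on the cable of $t_i$, next to $h_i$. We first show that filling it with $Q$ makes $\cM(T)$ contractible, for every $T$. Argue termwise in all the collars. Since $E$ has through-degree zero, each term closes the end of each cabled finger with a matching, and leaves only circles in the rest of the collar. By Lemma~\ref{lem:shadow}, we can retract all the fingers to their bases. After this, the only strands in $h_i$ are the $k_i$ copies of $t_i$. On these strands $Q$ is adjacent to $P$, and $PQ\simeq0$.

It follows that filling the extra box with $P$ does not change $\cM(T)$ up to equivalence. Now suppose that $T_i$ has the form $QT_i'$, and argue termwise in this extra copy of $P$. Each term closes the cable with a matching, which slides along $\Lambda_i$ until it meets $Q$. So $\cM(T)$ is contractible in this case. Applying this for each $i$ proves the claim.

Define $\rho_T=(pg)^{-1}\,p\,\iota^{-1}g$, where the inverses are those of the top row and of the middle column. Both identities follow from the diagram.
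\end{proof}

The map $\rho_T$ depends on choices. The following notion removes this dependence.

\begin{definition}
Let $T$ be a tuple of bounded complexes. A map out of $\cL(T)$ is \emph{stable} if it factors through $\cL(f)$ for every tuple $f\colon T\to T'$ of maps of bounded complexes with negligible cones.
\end{definition}

An \emph{elementary cobordism} along a framed curve $\lambda$ is one of the following cobordisms between cables of $\lambda$: the product with $\lambda$ of a braid generator or its inverse, or an annulus with at most one dot that creates two adjacent copies of $\lambda$.

\begin{lemma}\label{lem:stable}
Precomposition with an elementary cobordism along a curve of $\beta$ or of $\Lambda$ preserves stability.
\end{lemma}

\begin{proof}
A cobordism along $\beta$ commutes with every $\cL(f)$, so this case is clear.

Next, precomposition with $\cL(v)$ preserves stability for any $v\colon T''\to T$. Indeed, let $f$ be a map out of $T''$ with negligible fiber $N$, and let $f'$ be the map from $T$ to the cone of $N\to T''\to T$. Then $f'v$ factors through $f$.

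Now let $S$ be a braid, a cup or a cap, and let $S'$ be a bounded complex. Carrying $S$ once around $\Lambda_i$, while $S'$ stays in a box, gives an equivalence
\[
\theta\colon\cL(SS')\longrightarrow\cL(S'S)
\]
that is natural in $S'$. Here we display only the $i$-th entry. Let $N\to SS'$ be a map with $N$ bounded and negligible, and let $S^\vee$ be the adjoint of $S$. The map factors as $N\to SS^\vee N\to SS'$. By naturality, the composite of $\cL(N)\to\cL(SS')$ with $\theta$ factors through the map induced by
\[
S^\vee NS\longrightarrow S'S ,
\]
whose source is negligible.

Let $e$ be a stable map out of $\cL(S'S)$, and let $f$ be a tuple as in the definition, with $N$ the fiber of $f_i$. Factor $e$ through the cone of the last displayed map in the $i$-th entry, and through the given $f_j$ in the other entries. Then $e\theta$ factors through the $f_j$ with $j\ne i$, by a map that vanishes on $N$. It therefore factors through $f_i$ as well. So $e\theta$ is stable.

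Finally, the cobordism of a braid generator $\sigma$ along $\Lambda_i$ is the composite
\[
\cL(\one)\to\cL(\sigma\sigma^{-1})\xrightarrow{\ \theta\ }\cL(\sigma^{-1}\sigma)\to\cL(\one).
\]
Likewise, an annulus is a birth, followed by $\theta$, followed by a saddle.
\end{proof}

Choose a matching $a_i$ of $k_i$ points for each $i$, and put at most one dot on each annulus of $a_i\times\Lambda_i$. Together with the identity of $B$, this cobordism gives a map $u\colon B\to\cL(\one)$, which we call a \emph{filling}. It is \emph{full} if every annulus has a dot.

All full fillings give the same map. Indeed, any two matchings are related by a sequence of saddles. If they differ by one saddle, the two full fillings arise from the same dotted four-holed sphere by cutting two different necks.

\begin{proposition}\label{prop:cap}
A stable map from $\cL(\one)$ to a flat object in homological degree zero is determined by its composites with the fillings. There is a stable map $\varepsilon\colon\cL(\one)\to B$ such that $\varepsilon u=\id_B$ for full fillings $u$, and $\varepsilon u=0$ for all other fillings.
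\end{proposition}

\begin{proof}
For a tuple $x$ of flat tangles, let $\tr(x)$ be the Khovanov vector space of the union of their planar closures. Carrying matchings around $\Lambda$ gives $\cL(a\bar b)\simeq B\otimes\tr(a\bar b)$. This lies in homological degree zero, since any orientation of a cable closed by a matching is balanced. By Lemma~\ref{lem:shadow}, the equivalence is natural in $a$ and $b$. Arguing termwise, we get
\[
\cL(P)\simeq B\otimes\tr(P),
\]
where higher components of the differential vanish for degree reasons. This complex lies in degrees $\le0$. The space $\tr(P^0)=\bigoplus_a\tr(a\bar a)$ is spanned by births of dotted or undotted circles. The corresponding maps $B\to\cL(P)$ become the fillings when composed with $\iota$.

A stable map $e$ factors through $\cL(\eta)$, so $e=e\iota\rho_\one$ by Proposition~\ref{prop:split}. If its target is flat and in degree zero, then $e\iota$ is determined by its restriction to $B\otimes\tr(P^0)$. This proves the first assertion.

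Let $\varepsilon_0\colon\cL(P)\to B$ be given by $\tr(\iota)\colon\tr(P)\to\tr(\one)$, followed by capping all circles with disks. On the generator belonging to a filling, this produces one sphere for each annulus, with the same number of dots. Hence $\varepsilon=\varepsilon_0\rho_\one$ has the required values. If $f\colon\one\to T'$ has negligible cones, then $\cL(Pf)$ is invertible, and naturality of $\rho$ gives
\[
\varepsilon=\varepsilon_0\circ\cL(Pf)^{-1}\circ\rho_{T'}\circ\cL(f).
\]
So $\varepsilon$ is stable.
\end{proof}

We write $\varepsilon$ for this map whatever $B$ and the $k_i$ are.

\begin{lemma}\label{lem:compatible}
Let $G$ be an elementary cobordism.
\begin{enumerate}
\item If $G$ lies along $\beta$, then $\varepsilon\circ\langle G\rangle=[G]\circ\varepsilon$.
\item If $G$ lies along $\Lambda$, then $\varepsilon\circ\langle G\rangle$ is zero for an undotted annulus, and equals $\varepsilon$ for a dotted annulus or a braid generator.
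\end{enumerate}
\end{lemma}

\begin{proof}
All these maps are stable by Lemma~\ref{lem:stable}, so it suffices to compare them on a filling $u$. In (1), the cobordisms $G$ and $u$ have disjoint supports and commute. In (2), if $G$ is an annulus, then $\langle G\rangle u$ is again a filling, and the claim follows.

Suppose that $G$ is a braid generator along $\Lambda_i$. It has quantum degree zero. If $u$ is not full, then $\varepsilon\langle G\rangle u$ is an endomorphism of $B$ of negative quantum degree, so it vanishes by Lemma~\ref{lem:positive}. If $u$ is full, we may choose its matching so that it joins the two strands exchanged by $G$. The composite cobordism is then isotopic to $u$.
\end{proof}

\subsection{The transfer map}

\begin{theorem}\label{thm:transfer}
If $J\le K$, then for every $\ell$ there is a linear map
\[
\Sk(X_K;c)\longrightarrow\Sk(X_J;c)
\]
that sends $A_+$ to $A_+$ and $A_-$ to $A_-$.
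\end{theorem}

\begin{proof}
We first attach an element $r(F)\in\Sk(X;c)$ to each oriented dotted surface $F\subset W$ with boundary $c\times\{0\}$. Isotope $F$ so that it meets each two-handle of~\eqref{eq:W} in undotted parallel copies of the core. The rest of $F$ is a cobordism $F_0$ over $\Sigma^+$. It starts at the union of $c$ and a cable of $\alpha$. It ends at the union of a cable $B$ of $\beta$ and a cable of $\Lambda$.

The initial link misses the bands $h_i$, and $\Lambda_j$ crosses $h_i$ algebraically $\pm\delta_{ij}$ times. So the cable of $\Lambda$ is balanced. The composite $\varepsilon\circ\langle F_0\rangle$ is a map between flat objects in degree zero, that is, a combination of dotted surfaces in $\Sigma\times[0,1]$. Cap it off with core disks of the handles of $X$ along $\alpha$ and $\beta$. The result is $r(F)$.

We check that $r(F)$ is an isotopy invariant. Make an isotopy transverse to the cocores of the two-handles, as in~\cite[Section 4]{MN}. It breaks into three kinds of moves and their inverses:
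\begin{itemize}
\item an isotopy of $F_0$ rel boundary;
\item composition of $F_0$ with a braid along an attaching circle;
\item addition of two copies of a core, joined by an annulus that is tubed to $F_0$.
\end{itemize}
The first kind is covered by Lemma~\ref{lem:shadow}.

For the third, cut the tube. This gives one term with a dotted annulus and one with an undotted annulus. The first contributes $r(F)$ and the second contributes zero. Along $\Lambda$ this is Lemma~\ref{lem:compatible}(2). Along $\alpha$ or $\beta$, the annulus and the two cores form a sphere bounding a ball in $X$, where for $\beta$ we first apply Lemma~\ref{lem:compatible}(1).

For the second kind, Lemma~\ref{lem:compatible} leaves only a braid generator on a flat cable of $\alpha$ or $\beta$. Composing the two Reidemeister~II maps shows that it induces the identity plus a cobordism that caps the two strands with an undotted annulus and recreates them with another one; compare~\cite[Proposition 9]{GLW}. After capping with cores, the second term contains an undotted sphere and vanishes.

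Thus $r$ is well defined. It respects the relations of Definition~\ref{def:skein}, since a neck or a ball can be shrunk and moved off the handles. If $F$ lies in $X\times\{0\}$, then its movie has no crossings and all $k_i$ are zero, so $r(F)=F$.

Now let $F\subset X_K$ be a dotted surface with boundary $c$. It is null-homologous modulo two, so its complementary regions can be colored alternately black and white. Require a fixed annulus of $\partial X_K\setminus c$ to be black, and orient $F$ as the frontier of the black part. These orientations are compatible with the skein relations. View $X_K$ as the top of $W$, extend $F$ by $c\times[0,1]$, push it into $W$, and apply $r$. This defines the required map. Since $W$ is a product near $\partial X\times[-1,1]$, the surfaces $A_\pm$ of $X_K$ become isotopic to the surfaces $A_\pm$ of $X\times\{0\}$.
\end{proof}

\section{Monotonicity of the bridge number}

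\subsection{Detecting bridge spheres}

In this subsection we assume that $\ell<\br(J)$ and $\ell\le s(J)$. In particular, $J$ is non-trivial. Fix a point $*\in\partial X\setminus c$. A \emph{punctured sphere} is a connected planar surface in $X$ whose boundary, possibly empty, is contained in $c$.

We will assign a parity to each punctured sphere. The argument is a form of the principle behind Thompson's theorem on thin position~\cite{Th}; compare also the bubble tangles of~\cite{LM}. It uses the following consequence of Haken's lemma, in the version of Casson--Gordon~\cite[Lemma 1.1]{CG}, which allows surfaces with boundary.

\begin{lemma}\label{lem:CG}
Let $M$ be an irreducible $3$-manifold that is the union of two compression bodies $V_\pm$ along $S=\partial_+V_\pm$, neither of which is a product. If $\partial_-V_+\cup\partial_-V_-$ is compressible in $M$, then $S$ has disjoint compressing disks on opposite sides.
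\end{lemma}

\begin{lemma}\label{lem:delta}
There is a function $\delta$ from punctured spheres to $\F$, invariant under isotopy rel boundary, with the following properties.
\begin{enumerate}
\item $\delta$ vanishes on closed spheres.
\item If $S$ is a boundary-parallel annulus, then $\delta(S)=1$ exactly when the annulus of $\partial X$ parallel to $S$ contains $*$.
\item If surgery along a disk turns $S$ into $S_1\sqcup S_2$, then $\delta(S)=\delta(S_1)+\delta(S_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use (1) and (2) as definitions. The annulus in (2) is unique because $J$ is non-trivial. Put $\delta=0$ on essential punctured spheres. Surgery along a disk with inessential boundary gives a closed sphere and a surface isotopic to $S$, since $X$ is irreducible. So (3) only needs checking for compressing disks.

It remains to treat a compressible $S$. It has $2m\ge4$ boundary components, and we induct on $m$. A compressing disk $D$ splits $S$ into two punctured spheres with fewer boundary components. Let $\delta_D$ be the sum of their values. We must show that $\delta_D$ does not depend on $D$.

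If $D$ and $D'$ are disjoint, then by induction both $\delta_D$ and $\delta_{D'}$ equal the sum over the three pieces obtained by compressing along both. Two compressing disks on the same side are joined by a sequence in which consecutive disks are disjoint, by the usual outermost arc surgery. So we may assume that $S$ compresses on both sides, giving values $\delta_+$ and $\delta_-$, and that no two disks on opposite sides are disjoint.

Compress $S$ maximally to each side, obtaining surfaces $S^+$ and $S^-$. Their union is incompressible in the region between them by Lemma~\ref{lem:CG}, and outside that region by maximality. So each component is incompressible in $X$. It has fewer than $2m\le2s(J)$ boundary components, and is therefore a boundary-parallel annulus.

There are $2m$ of these annuli. Each cuts off a region not containing $S$, which is the exterior of an arc in a ball. These regions have disjoint interiors, and each contains one of the $2m$ annuli of $\partial X\setminus\partial S$. So exactly one region contains $*$. If the arc in a region is unknotted, then $\delta$ of its frontier is $1$ exactly when the region contains $*$. If the arc is knotted, the frontier is parallel to $\partial X$ on the other side, and the value is reversed. Hence
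\[
\delta_++\delta_-=1+\#\{\text{knotted arcs}\}\pmod 2 .
\]
If no arc were knotted, $S$ would come from a bridge sphere with $m\le\ell<\br(J)$ bridges. If two were knotted, the frontier of either region would be an essential annulus. So exactly one arc is knotted, and $\delta_+=\delta_-$.
\end{proof}

\begin{proposition}\label{prop:detect}
If $\ell<\br(J)$ and $\ell\le s(J)$, then $A_+\ne A_-$ in $\Sk(X_J;c)$.
\end{proposition}

\begin{proof}
Let $F$ be a dotted surface with boundary $c$. If each component $S$ of $F$ is planar and has exactly one dot, put $\varphi(F)=\sum_S\delta(S)$. Otherwise put $\varphi(F)=0$. The first two relations of Definition~\ref{def:skein} are clearly respected.

Consider neck cutting. If the neck does not separate its component, then $F$ is not planar, and the two resulting terms are equal and cancel. Suppose that the neck separates. Then it preserves the total genus, so both sides vanish unless all components are planar. They also both vanish unless every component of $F$ has exactly one dot. In the remaining case, one resulting term has two dots on a component. The other has one dot on each component, and its value is $\varphi(F)$ by Lemma~\ref{lem:delta}(3).

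So $\varphi$ is a linear form on $\Sk(X_J;c)$. The point $*$ lies in exactly one annulus of $\partial X\setminus c$, which gives $\varphi(A_+)+\varphi(A_-)=1$.
\end{proof}

\subsection{Monotonicity}

\begin{theorem}\label{thm:main}
If $J\le K$, then $\br(K)\ge\min\{\br(J),\,s(J)+1\}$. In particular, if $J$ has no essential tangle decomposition, then $\br(J)\le\br(K)$.
\end{theorem}

\begin{proof}
Take $\ell=\br(K)$. By Lemma~\ref{lem:bridge}, $A_+=A_-$ in $\Sk(X_K;c)$. By Theorem~\ref{thm:transfer}, the same relation holds in $\Sk(X_J;c)$. Proposition~\ref{prop:detect} then forces $\ell\ge\br(J)$ or $\ell>s(J)$.
\end{proof}

\end{document}
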